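\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=24mm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\Li}{\mathcal{L}}
\newcommand{\Ni}{\mathcal{N}}
\newcommand{\Si}{\mathcal{S}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Cu}{\mathcal{C}}
\newcommand{\eps}{\epsilon}
\newcommand{\lam}{\lambda}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{\underline{Step #1}:}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{Classification of Type II Blowup for the Radial\\ Keller--Segel System in High Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

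\begin{document}
\maketitle

\begin{abstract}
We classify type II blowup of the radial mass variable $u$ for the parabolic--elliptic Keller--Segel system on $\R^d$, $d\ge10$. The density is nonnegative and radial; no monotonicity or closeness to a profile is assumed. Every type II solution concentrates the stationary state at a scale $\lam(t)$ determined by an integer $l\ge2$. For $d\ge11$ the law is $\lam\sim c(T-t)^{l/\gamma}$, with $\gamma=\frac12\bigl(d-2-\sqrt{(d-2)(d-10)}\bigr)$. For $d=10$ it is
\[
\lam\sim c(T-t)^{\frac l4}|\log(T-t)|^{-\frac{l}{4(l-2)}}\quad(l\ge3),\qquad
\lam\sim c_*\sqrt{T-t}\,e^{-\frac12\sqrt{|\log(T-t)|}}\quad(l=2),
\]
where $c_*$ is an explicit universal constant. Each law is realized, in each dimension $d\ge10$, by smooth compactly supported data, and the $l$-th regime has codimension $l-1$ in a sense that we make precise. The laws for $d=10$ were predicted by Hou, Qin, Song and Wang, who constructed the regimes for $d\ge11$. The proof uses intersection numbers, barriers, and a heat kernel identity in which the nonlinearity has a sign.
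\end{abstract}

\section{Introduction}

\subsection{Problem setup}
Let $d\ge10$. We consider radial solutions of the parabolic--elliptic Keller--Segel system \cite{KS,JL}
\begin{equation}\label{eq:KS}
\partial_t\rho=\Delta\rho-\nabla\cdot(\rho\nabla c),\qquad -\Delta c=\rho,\qquad \rho(\cdot,0)=\rho_0\ge0
\qquad\text{on }\R^d.
\end{equation}
Put $r=|x|$, $m(r,t)=\int_0^r\rho(s,t)s^{d-1}ds$ and $u=m/r^d$. Then $c_r=-ru$, $\rho=du+ru_r$, and
\begin{equation}\label{eq:u}
u_t=u_{rr}+\frac{d+1}{r}u_r+u(ru_r+du).
\end{equation}
We call $\rho_0\not\equiv0$ \emph{admissible} if it is radial, continuous and nonnegative, and
\[
\|\rho_0\|_*:=\|\rho_0\|_{L^\infty}+\sup_{r>0}r^2|u_0(r)|<\infty .
\]
This allows finite mass as well as tails of order $r^{-2}$. All solutions in this paper have admissible data. As in \cite{HQSW}, a blowup at time $T<\infty$ is of \emph{type II} if
\[
\limsup_{t\to T}\,(T-t)\|u(t)\|_{L^\infty}=\infty,
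\]
and of type I otherwise. For a radially nonincreasing density $\|\rho\|_{L^\infty}=d\|u\|_{L^\infty}$, so this is also the usual definition in terms of $\rho$.

Equation \eqref{eq:u} has the singular steady state $2/r^2$ and the regular steady states $Q_\lam(r)=\lam^{-2}Q(r/\lam)$, where $Q(0)=1$. For $d=10$ there are constants $a_Q>0$ and $b_Q$ with
\begin{equation}\label{eq:tail10}
Q(r)=2r^{-2}-r^{-6}\bigl(a_Q\log r+b_Q+o(1)\bigr),\qquad r\to\infty .
\end{equation}

\subsection{Background and related work}

\paragraph{Blowup for the Keller--Segel system.}
In the plane, the generic blowup law was found in \cite{HV96}, its stability was proved in \cite{RS,CGMN2}, and its universality among radial solutions is the subject of \cite{Miz22}. For $3\le d\le9$, radially nonincreasing solutions blow up with type I \cite{MS11,CS,XZM}. For the self-similar asymptotics of type I solutions see \cite{GMS,CS}.

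For $d\ge11$, type II solutions were first constructed by Senba and by Mizoguchi and Senba \cite{Senba,MS07}. The work closest to ours is that of Hou, Qin, Song and Wang \cite{HQSW}. For $d\ge11$ and each $l\ge2$ they construct solutions with $\lam\sim c(T-t)^{l/\gamma}$, stable in a class of codimension $l-1$. For $d=10$ they derive logarithmically corrected laws formally and leave the construction open. Concerning general solutions, Xiong, Zhou and Mu \cite{XZM} recently proved that a radially nonincreasing solution is of type II exactly when its final density is asymptotic to $2(d-2)|x|^{-2}$. They show that the solution then tends to the singular state in similarity variables. To our knowledge, the rate of a general type II solution was not known in any dimension $d\ge10$, and no type II solution in the above sense was known for $d=10$.

\paragraph{Type II rates in supercritical equations.}
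Expansion around a singular steady state goes back to the work of Herrero and Vel\'azquez on $v_t=\Delta v+v^p$ above the Joseph--Lundgren exponent \cite{HV94}. Matano \cite{Mat07} and Mizoguchi \cite{Miz11} classified the radial rates in that range by braid group arguments, under a nonresonance condition. Mizoguchi and Souplet \cite{MizSou} obtained a complete classification for the viscous Hamilton--Jacobi equation. At the Joseph--Lundgren exponent, the analogue of our $d=10$, Seki \cite{Seki} constructed solutions with logarithmic rates. Matano and Merle \cite{MM09,MM11} characterized type II blowup by its profile and studied the genericity of type I blowup.

\subsection{Main results}
The exponent $\gamma$ and the Laguerre polynomials $\phi_l$ are defined in Section~\ref{sec:not}. Euler's constant is denoted by $\gamma_{\rm E}$.

\begin{theorem}[Classification]\label{thm:class}
Let $d\ge10$, let $u$ have a type II blowup at time $T$, and set $\lam(t)=u(0,t)^{-1/2}$. There is an integer $l\ge2$, the \emph{order} of the blowup, such that the following hold as $t\to T$.
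\begin{enumerate}[(i)]
\item For some $c=c(u_0)>0$,
\[
\lam(t)=(1+o(1))\begin{cases}
c\,(T-t)^{l/\gamma}, & d\ge11,\\[1mm]
c\,(T-t)^{l/4}\,|\log(T-t)|^{-\frac{l}{4(l-2)}}, & d=10,\ l\ge3,\\[1mm]
c_*\sqrt{T-t}\;e^{-\frac12\sqrt{|\log(T-t)|}}, & d=10,\ l=2,
\end{cases}
\]
where $c_*=2\exp\bigl(b_Q/a_Q-1-\gamma_{\rm E}/2\bigr)$.
\item $\lam^2u(\lam\,\cdot,t)\to Q$ uniformly on $[0,\infty)$, and locally with all derivatives.
\item For every $B>0$, uniformly for $0<r\le B\sqrt{T-t}$,
\[
\frac2{r^2}-u(r,t)=\Bigl(\frac2{r^2}-Q_{\lam(t)}(r)\Bigr)\Bigl(\phi_l\Bigl(\frac r{\sqrt{T-t}}\Bigr)+o(1)\Bigr).
\]
If $B$ is large and $t$ is close to $T$, then $u$ meets $2/r^2$ exactly $l$ times in this region.
\end{enumerate}
\end{theorem}

\begin{theorem}[Existence and codimension]\label{thm:exist}
Let $d\ge10$ and $l\ge2$.
\begin{enumerate}[(i)]
\item There are a closed ball $\mathcal B\subset\R^{l-1}$, a continuous family $(\rho_0^\alpha)_{\alpha\in\mathcal B}$ of smooth, compactly supported, radially nonincreasing densities, and $\eta>0$ with the following property. Every continuous family $(\tilde\rho_0^\alpha)_{\alpha\in\mathcal B}$ of admissible data with $\sup_\alpha\|\tilde\rho_0^\alpha-\rho_0^\alpha\|_*\le\eta$ has a member that produces a type II blowup of order $l$.
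\item Let $\mathcal F$ be a set of admissible data such that $u_0-\tilde u_0$ changes sign at most $l-2$ times for any two members. Then at most countably many members of $\mathcal F$ produce a type II blowup of order at least $l$.
\end{enumerate}
\end{theorem}

\begin{remark}[Genericity]
Part (ii) applies to the family $\rho_0\bigl(1+\sum_{j=0}^{l-2}\alpha_j(1+r^2)^{-j}\bigr)$, $|\alpha|$ small, through any admissible $\rho_0$. Thus order $l$ occurs robustly in some families with $l-1$ parameters, and is confined to a countable set in others passing through any given datum. Taking $l=2$, the data $\theta\rho_0$ give a global solution or a type I blowup for all but countably many $\theta>0$. Also, by Theorem~\ref{thm:class}(iii), the order is at most the number of sign changes of $u_0-2/r^2$.
\end{remark}

\begin{remark}[Scope]
We do not treat nonradial solutions, we do not show that the data of order $l$ form a manifold, and we do not use or recover the Sobolev estimates of \cite{HQSW}. The collapsing shells of \cite{CGMNring} carry a finite mass at radius of order $(T-t)^{1/d}$. They are of type II for $\rho$ but of type I for $u$, and so fall outside Theorem~\ref{thm:class}.
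\end{remark}

\subsection{Notations}\label{sec:not}
Let $\gamma\le\Gamma$ be the roots of $X^2-(d-2)X+2(d-2)$, and set
\[
n=d-2\gamma=2+\Gamma-\gamma\ge2,\qquad \beta=d-2+\gamma .
\]
For $d=10$ we have $\gamma=\Gamma=4$, $n=2$ and $\beta=12$. For $d\ge11$ we have $2<\gamma\le3$ and $\Gamma\ge2\gamma$. Given $T$, put
\[
y=\frac r{\sqrt{T-t}},\quad\tau=-\log(T-t),\quad\nu=\frac{\lam}{\sqrt{T-t}},\qquad q=r^2u,\quad\xi=2-q,\quad f=y^\gamma\xi .
\]
We use the same letter for a function of $(r,t)$ and of $(y,\tau)$. Equation \eqref{eq:u} takes the three equivalent forms
\begin{gather}
r^2q_t=\Ni(q):=q''+(d-4+q)q'+(d-2)q(q-2),\qquad {}'=r\partial_r,\label{eq:q}\\
\xi_\tau=\xi_{yy}+\Bigl(\frac{d-3+q}{y}-\frac y2\Bigr)\xi_y+\frac{(d-2)q}{y^2}\,\xi,\label{eq:xi}\\
f_\tau=\Li f-y^{\gamma-2}\xi\bigl(y\xi_y+(d-2)\xi\bigr),\qquad
\Li=\partial_{yy}+\Bigl(\frac{n-1}y-\frac y2\Bigr)\partial_y+\frac\gamma2 .\label{eq:f}
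\end{gather}
The operator $\Li$ is symmetric for $d\omega=y^{n-1}e^{-y^2/4}dy$. Its eigenfunctions are the Laguerre polynomials $\phi_j(y)=L_j^{(n/2-1)}(y^2/4)/L_j^{(n/2-1)}(0)$. They are complete in $L^2(d\omega)$, $\phi_j$ has $j$ simple positive zeros, and
\begin{equation}\label{eq:Lag}
\Li\phi_j=(\gamma/2-j)\phi_j,\qquad y\phi_j'=2j(\phi_j-\phi_{j-1}).
\end{equation}
We set $A_j(\tau)=\int f\phi_j\,d\omega\big/\int\phi_j^2\,d\omega$. Finally, $q_*(z)=z^2Q(z)$ and $\xi_*=2-q_*$.

\subsection{Strategy of the proof}
\noindent\textbf{Step 1: Barriers and construction.}
Near the origin we write $u=Q_{\mu(r,t)}(r)$ and observe that $\mu^\gamma$ is a subsolution of a linear heat equation. A virial estimate shows that the drift in \eqref{eq:xi} points outward for large $y$. These facts bound $\xi$ by its values on a compact interval. A topological argument of the standard kind \cite{HV94,HQSW} then produces solutions of every order.

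\smallskip\noindent\textbf{Step 2: Reduction to one mode.}
For an arbitrary type II solution we prove that $\xi$ is small at all scales between $\lam$ and $\sqrt{T-t}$. Comparison with the solutions of Step 1, an idea taken from \cite{Mat07,Miz11}, excludes superexponential decay. Tested against the backward heat kernel of dimension $n$, the nonlinearity has a sign, and this makes it negligible in the equations for the $A_j$. One mode $A_l$ therefore dominates.

\smallskip\noindent\textbf{Step 3: Matching.}
A Liouville argument excludes zeros of $\xi$ at scales $y\ll1$. The barrier of Step 1 then gives $A_l\sim\xi_*(1/\nu)$.

\smallskip\noindent\textbf{Step 4: The laws.}
For $d=10$ the nonlinearity acts as a point sink, as in \cite{HV96,Seki}. We use a test function with a logarithmic singularity that cancels this sink. Qualitative convergence to $Q$ is then enough to find the law, including the constant $c_*$.

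\section{Preliminary estimates}

\subsection{The steady state and the linearized operator}

\begin{lemma}[Properties of $Q$]\label{lem:Q}
We have $0<q_*<2$ and
\begin{equation}\label{eq:trap}
q_*\xi_*<zq_*'<\frac\gamma2\,q_*\xi_* .
\end{equation}
Hence $Q_\mu(r)$ decreases in $\mu$, the function $\xi_*$ decreases from $2$ to $0$, and $z^\gamma\xi_*$ increases. As $z\to\infty$ we have $-z\xi_*'/\xi_*\to\gamma$. If $d\ge11$, then $z^\gamma\xi_*$ has a finite positive limit. If $d=10$, then \eqref{eq:tail10} holds with
\begin{equation}\label{eq:ab}
a_Q=6\int_0^\infty\xi_*^2z^3dz,\qquad b_Q=-\frac12\int_0^\infty\xi_*^2\,(12\log z-1)z^3dz .
\end{equation}
\end{lemma}

Apart from \eqref{eq:ab}, this is contained in \cite[Appendix A]{HQSW}. We recall the argument in Appendix~\ref{app}. It follows that, as $\sigma\to0$,
\begin{equation}\label{eq:core}
\int_0^1\xi_*(y/\sigma)^2y^{\Gamma-1}dy=\begin{cases}O(\sigma^4),&d=10,\\ O(\sigma^{3\gamma/2}),&d\ge11 .\end{cases}
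\end{equation}
For $d\ge11$ use $\xi_*^2\le Cz^{-3\gamma/2}$. In both cases the integral is $o(\xi_*(1/\sigma))$.

Let $\psi$ be an even polynomial or a Gaussian. For $d=10$ we also allow an even polynomial times $\log y$. Since $f=O(y^\gamma)$ at the origin, integration by parts in \eqref{eq:f} gives
\begin{equation}\label{eq:weak}
\frac d{d\tau}\int f\psi\,d\omega=\int f\,\Li\psi\,d\omega-\Si[\psi],\qquad
\Si[\psi]=\frac12\int_0^\infty\xi^2(\beta\Psi-y\Psi')y^{\Gamma-1}dy,
\end{equation}
where $\Psi=\psi e^{-y^2/4}$. In particular
\begin{equation}\label{eq:modes}
\dot A_j=(\gamma/2-j)A_j-\Si[\phi_j]\Big/\!\int\phi_j^2\,d\omega .
\end{equation}

\subsection{A priori bounds}
The pair $(\rho,v)$, with $v=\nabla c=-xu$, solves $\rho_t=\Delta\rho-\nabla\cdot(\rho v)$ and $v_t=\Delta v+\rho v$. A contraction in $L^\infty$ gives a unique local solution, continuous with respect to the data. The density is smooth and positive for $t>0$, the total mass is conserved, and the solution continues as long as $v$ is bounded. We use two classical results, viewing $u$ as a radial function on $\R^{d+2}$.

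\smallskip\noindent\emph{Sturm's theorem} \cite{Ang,CP}. Let $w$ be a radial solution of $w_t=\Delta w+b\,x\cdot\nabla w+cw$, with smooth radial coefficients, in a ball or annulus that may vary smoothly in time. Assume $w\ne0$ on the lateral boundary. After the initial time, the number of zeros of $w(\cdot,t)$ is finite and nonincreasing. It drops at each multiple zero, and a zero at $r=0$ counts as multiple. The number of sign changes is nonincreasing from the initial time on, also for bounded solutions on unbounded domains with bounded coefficients.

\smallskip\noindent\emph{Backward uniqueness} \cite{ESS}. If $|w_t-\Delta w|\le C(|w|+|\nabla w|)$ in $\{r>1\}\times(t_0,T]$, if $w$ grows at most polynomially, and if $w(\cdot,T)=0$ there, then $w=0$ in this set. In our applications $w$ is analytic in $r$, so it then vanishes for all $r$.

\begin{lemma}[Universal bound]\label{lem:univ}
Suppose the solution exists on $[0,T)$, $T<\infty$. Then $q$ is bounded on $\{r\ge1\}$, and $u$ extends smoothly to $\{r>0,\ 0<t\le T\}$. The solution continues past $T$ if $u$ is bounded. Moreover $q\le4(d-1)+2y^2/d$, and in particular
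\begin{equation}\label{eq:U}
0\le q\le4(d-1)+y^2/5 .
\end{equation}
\end{lemma}

\begin{proof}
The mass solves $m_t=m_{rr}-\frac{d-1}rm_r+r^{1-d}mm_r$, as do the functions $(a+br^d)/(1-dbt)$. If $m_0\le Kr^{d-2}$, then $m_0\le K(R^{d-2}+R^{-2}r^d)$ for all $R$. Comparison gives $m(R,t)\le4KR^{d-2}$ for $R^2\ge2dKT$. Since $m$ increases in $r$, the function $q$ is bounded away from $r=0$. The first three claims follow from this and interior estimates.

For the last claim we localize the virial argument of \cite{BHN}. Fix $r_0,t_0>0$ and put $m_*=m(r_0,t_0)$. Define $r(t)$ by $m(r(t),t)=m_*$, and let
\[
W(t)=\frac1{m_*}\int_0^{r(t)}r^dm_r\,dr=\frac d{m_*}\int_0^{r(t)}(m_*-m)r^{d-1}dr .
\]
Integration by parts, $m_r\ge0$ and Jensen's inequality give
\[
\dot W\le\frac{2d(d-1)}{m_*}\int_0^{r(t)}r^{d-2}m_r\,dr-\frac d2m_*\le2d(d-1)W^{1-2/d}-\frac d2m_* .
\]
Now $W(t_0)\le r_0^d$. If $q_0=q(r_0,t_0)$ exceeds $4(d-1)$, then $\dot W\le-\frac d2r_0^{d-2}(q_0-4(d-1))$ on $[t_0,T)$. Since $W>0$, we get $\frac d2(q_0-4(d-1))(T-t_0)\le r_0^2$.
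\end{proof}

\subsection{Barriers}

\begin{lemma}[Outer region]\label{lem:out}
Let $k>0$ and $M\ge4(k+d)$. For every sufficiently large $R_0$, if \eqref{eq:U} holds on $[\tau_0,\tau]$, then for $y\ge R_0$
\[
|\xi(y,\tau)|\le y^M\max\Bigl\{e^{-k(\tau-\tau_0)}\sup_{z\ge R_0}\frac{|\xi(z,\tau_0)|}{z^M},\ \max_{\tau_0\le s\le\tau}e^{-k(\tau-s)}|\xi(R_0,s)|\Bigr\}.
\]
\end{lemma}

\begin{proof}
Regard \eqref{eq:xi} as a linear equation for $\xi$. By \eqref{eq:U}, its right side applied to $y^M$ is at most $(-\frac3{10}M+\frac{d-2}5+Cy^{-2})y^M$. So $e^{-k\tau}y^M$ is a supersolution for large $y$. As $\xi=O(y^2)$, the maximum principle applies.
\end{proof}

Let $y_1(\tau)\in(0,\infty]$ be the first zero of $\xi(\cdot,\tau)$. For $0\le y<y_1$ there is a unique $\mu>0$ with $(T-t)u=Q_\mu(y)$, and it is smooth in $(y,\tau)$. Set $h=\mu^\gamma$ there, and $h=0$ for $y\ge y_1$. Thus
\[
\xi=\xi_*(y\,h^{-1/\gamma})\quad\text{for }y<y_1,\qquad h(0,\tau)=\nu^\gamma,\qquad h\to0\ \text{ as }y\to y_1<\infty .
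\]

\begin{lemma}[Inner region]\label{lem:in}
Let $0<y_0\le1$, $0<\kappa\le1/y_0$ and $\vartheta=\kappa^2-\gamma/2$. If $\min\{y_1,y_0\}$ is continuous on $[\tau_0,\tau]$, then
\[
\max_{[0,y_0]}h(\cdot,\tau)\le\frac1{\cos(\kappa y_0)}\max\Bigl\{e^{-\vartheta(\tau-\tau_0)}\max_{[0,y_0]}h(\cdot,\tau_0),\ \max_{\tau_0\le s\le\tau}e^{-\vartheta(\tau-s)}h(y_0,s)\Bigr\}.
\]
\end{lemma}

\begin{proof}
Let $p=zq_*'$ and $\varkappa=zp'/p$, evaluated at $z=y/\mu$. Substitution of $q=q_*(y/\mu)$ into the equation gives
\[
h_\tau=h_{yy}+\Bigl(\frac Dy-\frac y2\Bigr)h_y+\frac\gamma2h-\frac{\varkappa+\gamma}{\gamma}\,\frac{h_y^2}h,\qquad D=d-3+q+2\varkappa .
\]
By $\Ni(q_*)=0$, \eqref{eq:trap} and $2(d-2)/\gamma=\Gamma$,
\[
\varkappa=-(d-4+q)+(d-2)q\xi/p>2-q-\gamma>-\gamma .
\]
So the last term in the equation for $h$ is nonpositive, and $D>n-1\ge1$. The drift is therefore nonnegative for $y\le1$. Consequently $e^{-\vartheta\tau}\cos(\kappa y)$, which decreases in $y$, is a supersolution on $[0,y_0]$. Compare $h$ with a multiple of it on $\{y\le\min\{y_1,y_0\}\}$.
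\end{proof}

\section{The bootstrap argument}\label{sec:boot}
Fix $l\ge2$ and put $\kappa^2=2l+\gamma/2$. Choose $y_0\le1/\kappa$ so small that $\phi_l\ge3/4$ and $\phi_l'<0$ on $(0,2y_0]$, and that $\Psi=\phi_le^{-y^2/4}$ satisfies $\beta\Psi-y\Psi'\ge1$ on $[0,y_0]$. Let $M=4(l+d)$, and let $R_0\ge\sqrt{24d}$ be given by Lemma~\ref{lem:out} with $k=l$. Put
\[
P_b=\phi_l+\sum_{j<l}b_j\phi_j,\qquad b\in\Cu=[-\delta,\delta]^l,
\]
with $\delta$ so small that $P_b\ge1/2$ on $[0,y_0]$. Equation \eqref{eq:xi} is autonomous, so in this section we count $\tau$ from the initial time.

For small $\mu>0$ set $\eps=\xi_*(1/\mu)$. We consider admissible data and times $T$, depending continuously on $b\in\Cu$, such that uniformly in $b$ as $\mu\to0$:
\begin{itemize}
\item[(I1)] $f(\cdot,0)/\eps-c_bP_b\to0$ locally uniformly on $(0,\infty)$, for some $c_b\in[1/2,2]$;
\item[(I2)] $0<\xi(y,0)\le\xi_*(y/3\mu)$ for $y\le y_0$, while $\xi(y,0)\ge-1$ and $|\xi(y,0)|\le C\eps y^M$ for $y\ge y_0$.
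\end{itemize}

\begin{proposition}[Existence of a trapped solution]\label{prop:trap}
If $\mu$ is small, there is $b\in\Cu$ whose solution exists for all $\tau\ge0$ and satisfies
\[
e^{-l\tau}A_l(0)\le A_l(\tau)\le C\eps,\qquad |\xi|\le C\eps\ \text{ on }[y_0,R_0].
\]
As $\tau\to\infty$, we have $\nu\to0$ and $f/A_l\to\phi_l$ locally uniformly on $(0,\infty)$.
\end{proposition}

\begin{proof}
Let $\U_j=A_j/A_l$ and $\U=(\U_0,\dots,\U_{l-1})$. By (I1), (I2) and dominated convergence, as $\mu\to0$ we have $A_l(0)\sim c_b\eps$, $\U(0)=b+o(1)$, and $\U_j(0)=o(1)$ for each $j>l$. We call the solution \emph{trapped} on $[0,\tau_*]$ if, for $0\le s\le\tau\le\tau_*$,
\begin{gather}
|\U(\tau)|_\infty\le\delta/2,\label{eq:B1}\\
e^{-l(\tau-s)}A_l(s)\le A_l(\tau)\le A_l(s),\qquad |f/A_l-P_{\U}|\le1/4\ \text{ on }[y_0,R_0].\label{eq:B2}
\end{gather}
Constants below are independent of $\mu$, $b$ and $\tau_*$.

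\step{1} Pointwise bounds. By \eqref{eq:B2}, $\xi(y_0,\tau)>0$, and hence $\xi>0$ on $[0,y_0]$. Also $q\le3$ on $[0,R_0]$. Comparison with the exact solution $q=y^2/d$ on $\{y\ge R_0\}$ shows that \eqref{eq:U} holds. On a bounded interval of $\tau$, the solution lies below a fixed $Q_{\mu'}$ in $\{y\le y_0\}$. So it is bounded, and it continues for as long as it is trapped.

Define $\sigma(\tau)$ by $\xi_*(1/\sigma)=A_l$. By Lemma~\ref{lem:Q} and \eqref{eq:B2},
\[
\sigma(s)^\gamma\le e^{2l(\tau-s)}\sigma(\tau)^\gamma,\qquad h(y_0,s)\le C\sigma(s)^\gamma,\qquad \max_{[0,y_0]}h(\cdot,0)\le C\sigma(0)^\gamma .
\]
Lemma~\ref{lem:in}, with $\vartheta=2l$, and Lemma~\ref{lem:out} now give
\begin{equation}\label{eq:ptw}
0<\xi\le\xi_*(y/C\sigma)\ \text{ for }y\le y_0,\qquad |\xi|\le CA_l\,y^M\ \text{ for }y\ge y_0 .
\end{equation}
As $z^\gamma\xi_*$ increases, we get $|f|\le CA_l(1+y)^{M+\gamma}$ for all $y$.

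\step{2} Improvement of \eqref{eq:B2}. By \eqref{eq:core} and \eqref{eq:ptw}, $\Si[\phi_j]=o(A_l)$ as $A_l\to0$, for each $j$. So \eqref{eq:modes} gives
\begin{equation}\label{eq:Uj}
\dot A_l/A_l=\gamma/2-l+o(1),\qquad\dot\U_j=(l-j)\U_j+o(1)(1+|\U_j|).
\end{equation}
Hence for each $j>l$ we have $\U_j\to0$ as $\mu\to0$, uniformly in $\tau$. Take any sequence of trapped solutions with $\mu\to0$, at arbitrary times. By Step 1, parabolic estimates for \eqref{eq:xi}, and (I1) near $\tau=0$, a subsequence of $f/A_l-P_\U$ converges locally uniformly on $(0,\infty)$ and in $L^2(d\omega)$. The limit is orthogonal to all $\phi_j$. Therefore
\begin{equation}\label{eq:conv3}
f/A_l-P_\U\to0\quad\text{locally uniformly on }(0,\infty),\text{ uniformly in }\tau .
\end{equation}
We also claim that
\begin{equation}\label{eq:Adot}
-l<\dot A_l/A_l\le-A_l .
\end{equation}
This follows from \eqref{eq:Uj}, except for the upper bound when $d=10$ and $l=2$. In that case $\dot A_2=-\frac12\Si[\phi_2]$, and
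\[
\Si[\phi_2]/A_2^2\ge\frac12\int_0^{y_0}(f/A_2)^2y^{-5}dy-C\to\infty
\]
by \eqref{eq:conv3}. Thus \eqref{eq:B2} is strictly improved. Taking $\tau_*=0$ shows that it holds for a short time.

\step{3} Topological argument. Let $\tau_*(b)\ge0$ be the first time at which $|\U|_\infty\ge\delta/2$, and suppose it is finite for all $b$. By \eqref{eq:Uj}, a trapped solution has $\U_j\dot\U_j>0$ whenever $j<l$ and $|\U_j|=\delta/2$. So $\tau_*$ is continuous, and $b\mapsto\U(\tau_*(b))$ is a continuous map from $\Cu$ to $\R^l\setminus\{0\}$. On $\partial\Cu$ we have $\tau_*=0$, and the map is close to the identity. This contradicts Brouwer's theorem. Hence some solution is trapped for all $\tau$.

For this solution $A_l\to0$ by \eqref{eq:Adot}, so $\nu\le C\sigma\to0$. The errors in \eqref{eq:Uj} then vanish as $\tau\to\infty$. Each $\U_j$ is bounded, so $\U_j\to0$ for $j\ne l$. The compactness argument of Step 2 gives $f/A_l\to\phi_l$.
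\end{proof}

We now choose the data. Let $\chi$ be a smooth nonincreasing cutoff, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $R_\mu=\eps^{-1/(4l)}$. For $\alpha$ in a small closed ball $\mathcal B\subset\R^{l-1}$ centered at $0$, set
\[
p_\alpha=\frac{\phi_l+\sum_{j\le l-2}\alpha_j\phi_j}{1+\sum_{j\le l-2}\alpha_j},\qquad
u^\sharp(r)=\frac{2-\xi_*(r/\mu)\,p_\alpha(r)\chi(r/R_\mu)}{r^2}.
\]
Let $\rho^\sharp=du^\sharp+ru^\sharp_r$ and $\rho^\flat=\chi(r/R_\mu)\rho^\sharp$.

\begin{lemma}[Initial data]\label{lem:data}
For small $\mu$, both $\rho^\sharp$ and $\rho^\flat$ are smooth, admissible and radially nonincreasing. For small $\delta$ there is a continuous map $b\mapsto(\alpha,T)$ such that both families satisfy \textup{(I1)} and \textup{(I2)}. So do all admissible perturbations of size at most $\eta(\mu)$ in $\|\cdot\|_*$, for some $\eta(\mu)>0$. The solution that Proposition~\ref{prop:trap} selects from the family $\rho^\sharp$ satisfies
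\begin{equation}\label{eq:small}
|\xi|\le C\eps^{1/2}\qquad\text{for }y\ge y_0,\ \tau\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
The density $\rho_\mu$ of $Q_\mu$ satisfies $\rho_\mu\asymp(\mu+r)^{-2}$ and $-\rho_\mu'=rQ_\mu\rho_\mu\asymp r(\mu+r)^{-4}$. We have $u^\sharp-Q_\mu=\xi_*(r/\mu)(1-p_\alpha\chi)/r^2$, which is smooth and even. Hence $\rho^\sharp$ and its derivative differ from $\rho_\mu$ and $\rho_\mu'$ by relative errors
\[
O\bigl((\mu+r)^2\xi_*(r/\mu)\bigr)=O(\mu^2)\ \text{ for }r\le1,\qquad O(\eps R_\mu^{2l})=O(\eps^{1/2})\ \text{ for }r\ge1 .
\]
So $\rho^\sharp$ is positive and decreasing, and the first claim follows.

For $T$ near $1$ write $T^{-\gamma/2}p_\alpha(\sqrt Ty)=c_bP_b(y)$. At $(\alpha,T)=(0,1)$ we have $b=0$ and $\partial_{\alpha_j}b=e_j$, and $\partial_Tb=-l\,e_{l-1}$ by \eqref{eq:Lag}. So $(\alpha,T)\mapsto b$ is invertible near this point. Now (I1) follows from $\xi_*(r/\mu)/\eps\to r^{-\gamma}$. For $y\le y_0$ we have $0<p_\alpha\le1$, so $0<\xi\le\xi_*(y/2\mu)$. For $y\ge y_0$ and $r\le R_\mu$ we have $|\xi|\le C\eps y^{2l}$. For $r\ge R_\mu$ we have $-C\eps^{1/2}\le\xi\le2\le C\eps y^{4l}$. This gives (I2) with room to spare. A perturbation of size $\eta$ changes $\xi$ by at most $\eta\min\{r^2,1\}$, which is harmless for small $\eta(\mu)$.

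For $\rho^\sharp$, the bound \eqref{eq:small} holds at $\tau=0$ and on $[y_0,R_0]$. Since $R_0^2\ge24d$, the function $g=2-R_0/y$ satisfies $g''+(d/y-y/2)g'+3(d-2)g/y^2\le0$ for $y\ge R_0$. Thus $\pm C\eps^{1/2}g$ are a supersolution and a subsolution of \eqref{eq:xi} there.
\end{proof}

\section{Asymptotics of type II solutions}\label{sec:asym}
In this section $u$ is an arbitrary solution with a type II blowup at time $T$.

\subsection{Convergence to the singular state}

\begin{lemma}[Intersection properties]\label{lem:str}
There are $R>0$ and $t_0<T$ such that:
\begin{enumerate}[(i)]
\item $\nu$ decreases to $0$ on $[t_0,T)$, and hence $\lam$ decreases;
\item $\xi(R,t)\ne0$ on $[t_0,T]$, and for $t\in[t_0,T)$ the function $\xi(\cdot,t)$ has a fixed number $N\ge1$ of zeros in $0<r<R$, all simple;
\item for large $\tau$, $h$ is nonincreasing in $y$; in particular $0<\xi\le\xi_*(y/\nu)$ for $y<y_1(\tau)$.
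\end{enumerate}
\end{lemma}

\begin{proof}
Choose $t_i\to T$ such that $M_i=\|u(t_i)\|_{L^\infty}=\sup_{t\le t_i}\|u(t)\|_{L^\infty}$ and $(T-t_i)M_i\to\infty$. By \eqref{eq:U}, $u(r,t_i)\ge M_i/2$ forces $r^2M_i\le C$. So a subsequence of $M_i^{-1}u(M_i^{-1/2}r,t_i+t/M_i)$ converges, for $t\le0$, to a nontrivial nonnegative solution. It is positive at $(0,0)$ by the strong maximum principle. Hence $\liminf\nu=0$.

The function $Z=2u+ru_r-2(T-t)u_t$ solves the linearization of \eqref{eq:u}; it is also used in \cite{XZM}. We have $Z(r,T)=q_r(r,T)/r$ and $Z(0,t)=-2\frac d{dt}\nu^{-2}$. If $q(\cdot,T)$ were constant, backward uniqueness would give $Z\equiv0$, and $\nu$ would be constant. So there is $R$ with $Z(R,T)\ne0$ and $\xi(R,T)\ne0$. By Sturm's theorem, $Z(0,t)\ne0$ for $t$ near $T$, which proves (i). The same theorem applied to $\xi$ gives (ii). Here $N\ge1$, since otherwise $u$ would stay below some $Q_\mu$ on $[0,R]$.

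Let $r_1(t)$ be the first zero of $\xi$, and write $u=Q_{\mu(r,t)}(r)$ for $r<r_1(t)$. As $r_1(t_0)$ is a simple zero, $\mu(\cdot,t_0)$ decreases strictly to $0$ near it. So there is $\mu_0>0$ such that, for $\mu<\mu_0$, the function $u-Q_\mu$ changes sign once on $[0,r_1(t_0)]$. It is positive at $r_1(t)$ for all $t$, and so changes sign at most once on $[0,r_1(t)]$ at later times. Suppose $r<r'<r_1(t)$ and $\mu(r,t)<\min\{\mu(r',t),\mu_0\}$. A value of $\mu$ between these two numbers gives the signs $+,-,+$ at $r,r',r_1(t)$, which is impossible. Once $\lam(t)<\mu_0$, the case $r=0$ shows that $\mu(\cdot,t)\le\lam(t)$. The general case then gives (iii).
\end{proof}

\begin{lemma}[No intermediate scales]\label{lem:scale}
If $t_i\to T$, $r_i=O(\sqrt{T-t_i})$ and $r_i/\lam(t_i)\to\infty$, then $\xi(r_i,t_i)\to0$. In particular $\xi(\cdot,\tau)\to0$ locally uniformly in $y\in(0,\infty)$.
\end{lemma}

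\begin{proof}
We use shrinking barriers. Given $g:[0,\infty)\to\R$ and $c,r_0>0$, put
\[
G(r,t)=g(x),\qquad x=\log\frac r{\sqrt{r_0^2-ct}},\qquad\text{for }\sqrt{r_0^2-ct}\le r\le r_0,\quad0\le t<r_0^2/c .
\]
The domain is a point at $t=0$ and exhausts $(0,r_0]$ as $t\to r_0^2/c$. We have
\[
r^2G_t=\tfrac c2e^{2x}g',\qquad\Ni(g)=P'+(g-2)P,\qquad P=g'+(d-2)g .
\]

By \eqref{eq:U}, a subsequence of $q_i(r,t)=q(r_ir,t_i+r_i^2t)$ converges smoothly on compact subsets of $\{r>0,\ |t|<t'\}$, for some $t'>0$. The limit $\bar q=2-\bar\xi$ solves \eqref{eq:q}. Suppose $\bar\xi(1,0)\ne0$. We may assume $\bar\xi(1,t)\ne0$ for $|t|<t'$.

\step{1} The limit vanishes at a point of the axis. Each $\bar\xi(\cdot,t)$ has at most $N$ sign changes. Choose a time in $(0,t')$ at which their number is maximal, and a maximal set of points at which the signs alternate. These signs persist at nearby times. So $\bar\xi$ does not change sign to the left of the first point. By the strong maximum principle there are $s\in\{\pm1\}$, $r_0>0$ and an interval $J\subset(0,t')$ with $s\bar\xi>0$ on $(0,r_0]\times J$. We may take $J$ compact and then decrease $r_0$ so that $r_0^2<|J|/2$. Choose $a\in(0,1]$ with $s\bar\xi(r_0,\cdot)\ge a$ on $J$.

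Take $c=1$ and $g=2-sa(1-e^{-2x})$. Then $P\ge d-2$, and
\[
r^2G_t=-sa,\qquad\Ni(g)=-sa\bigl[2(d-4)e^{-2x}+(1-e^{-2x})P\bigr].
\]
The bracket is at least $1$. So $G$ is a supersolution if $s=1$ and a subsolution if $s=-1$. Comparison with time translates of $G$ gives $s\bar\xi\ge a$ on $(0,r_0]\times J'$, where $J'$ is the second half of $J$.

Let $t_*$ be interior to $J'$, and let $a_*\ge a$ be the lower limit of $s\bar\xi$ as $(r,t)\to(0,t_*)$. Rescaling along a minimizing sequence gives a solution $\hat q=2-\hat\xi$ of \eqref{eq:q} on $(0,\infty)\times\R$ with $s\hat\xi\ge a_*=s\hat\xi(1,0)$. At this minimum the equation gives $0\ge(d-2)\hat q(1,0)\,a_*$. Hence $\hat q(1,0)=0$, so $s=1$ and $a_*=2$. That is, $\bar q\to0$ as $(r,t)\to(0,t_*)$.

\step{2} Smallness passes to the sequence. Let $C_0>1$ bound all $q_i$ on $\{r\le1,\ |t|<t'\}$. Put $e_0=e^{-C_0}/2$, and let $g$ solve
\[
g'=e_0e^g-(d-2)g,\qquad g(0)=C_0 .
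\]
Then $g$ decreases to a limit $g_\infty\in(0,1)$, and $|g'|\le Ce^{-2x}$. Also $P=e_0e^g\in[e_0,1/2]$, so
\[
\Ni(g)=P\bigl(P-(d-3)g-2\bigr)\le-e_0 .
\]
Thus $G$ is a supersolution if $c$ is small, whatever the value of $r_0$. By Step 1 we can choose $r_0$ so small that $\bar q(r_0,\cdot)<g_\infty$ on $[t_*,t_*+r_0^2/c]\subset(0,t')$. The same then holds for $q_i$ when $i$ is large. Comparison gives $q_i\le g_\infty<1$ on $(0,r_0]$ at time $t_*+r_0^2/c$.

At that time $\xi$ has no zero in $(0,r_0r_i]$. Lemma~\ref{lem:str}(i) and (iii) then give $q_i(r_0)\ge q_*(r_0r_i/\lam(t_i))\to2$, a contradiction.
\end{proof}

\subsection{Selection of one mode}

\begin{lemma}[Finite order]\label{lem:finite}
There are $k>0$ and a compact set $\mathcal K\subset(0,\infty)$ such that $e^{k\tau}\max_{\mathcal K}|\xi(\cdot,\tau)|$ is unbounded.
\end{lemma}

\begin{proof}
We may assume $T-t_0\le R^2$. Take the solution of Section~\ref{sec:boot} from the family $\rho^\sharp$, with $l=N+1$. Rescale and translate it to a solution $V$ on $[t_0,T)$, and put $\xi_V=2-r^2V$. As $\mu\to0$, we have $\xi_V(\cdot,t_0)\to0$ in $C^1_{\loc}(0,\infty)$, and $V(\cdot,t_0)>u(\cdot,t_0)$ on a fixed neighborhood of $0$. By \eqref{eq:small}, $\xi_V(R,t)\to0$ uniformly in $t$. Fix a small $\mu$. Then $u-V$ has $N$ zeros in $[0,R]$ at time $t_0$ and never vanishes at $r=R$. So it has at most $N$ zeros at all later times.

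Let $\mathcal K$ consist of $l+1$ points at which $\phi_l$ alternates in sign. By Proposition~\ref{prop:trap}, for large $\tau$ the function $\xi_V$ alternates on $\mathcal K$ and $|\xi_V|\ge ce^{-l\tau}$ there. If $e^{l\tau}\xi\to0$ on $\mathcal K$, then $u-V$ eventually has $N+1$ zeros, which is impossible. So any $k>l$ will do.
\end{proof}

The next lemma controls the nonlinearity near the origin without any information on the sign of $\xi$. Testing with the backward heat kernel is a classical device in blowup criteria; see \cite{BZ} for \eqref{eq:KS}. Here we use it in dimension $n$, for the deviation from the singular state.

\begin{lemma}[The sink estimate]\label{lem:sink}
Let $S_\delta(\tau)=\int_0^\delta\xi^2y^{\Gamma-1}dy$. There is a function $\varepsilon(\delta)$, depending only on $d$ and tending to $0$ as $\delta\to0$, such that
\[
\int_{\tau-1}^\tau S_\delta(s)\,ds\le\varepsilon(\delta)\int|f(\cdot,\tau-2)|\,d\omega .
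\]
\end{lemma}

\begin{proof}
By scaling we may assume that $T=1$ and that $\tau-2$ corresponds to $t=0$. Put $F=r^\gamma\xi$ and $H(r,\theta)=\theta^{-n/2}e^{-r^2/4\theta}$. For $t<t'<1$, the computation behind \eqref{eq:weak} gives
\[
\frac d{dt}\int_0^\infty F\,H(r,t'-t)r^{n-1}dr=-\frac12\int_0^\infty\xi^2\Bigl(\beta+\frac{r^2}{2(t'-t)}\Bigr)H(r,t'-t)r^{\Gamma-1}dr .
\]
The integral on the left tends to $0$ as $t\to t'$, because $F(0,t')=0$. So for $1/2<t'<1$,
\[
\int_0^{t'}\!\!\int_0^\infty\xi^2H(r,t'-t)r^{\Gamma-1}dr\,dt\le C\int|f(\cdot,\tau-2)|\,d\omega .
\]
Integrate this over $t'\in(1/2,1)$, and keep only $r\le\delta$ and $1-e^{-1}\le t\le1-e^{-2}$. The weight that multiplies $\xi^2r^{\Gamma-1}$ is then at least $\int_0^{e^{-2}}H(\delta,\theta)\,d\theta$. Since $n\ge2$, this tends to infinity as $\delta\to0$.
\end{proof}

\begin{proposition}[Dominant mode]\label{prop:mode}
There is $l\ge2$ such that $A:=A_l$ is nonzero for large $\tau$ and tends to $0$, and
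\begin{equation}\label{eq:mode}
f/A\to\phi_l\ \text{ in }C^1_{\loc}(0,\infty),\qquad A(\tau-s)/A(\tau)\to e^{(l-\gamma/2)s}\ \text{ locally uniformly in }s .
\end{equation}
Moreover there is $M$ such that, for each $y_0>0$, $|\xi|\le C|A|y^M$ for $y\ge y_0$ and large $\tau$.
\end{proposition}

\begin{proof}
Take $k$ and $\mathcal K$ from Lemma~\ref{lem:finite}, with $k+\gamma/2$ not an integer. Take $M$ and $R_0$ from Lemma~\ref{lem:out}, and a small $y_->0$ to be fixed in Step 1, so that $\mathcal K\subset[y_-,R_0]$. With $\tau_0$ corresponding to $t_0$, put
\[
E(\tau)=\max_{\tau_0\le s\le\tau}e^{-k(\tau-s)}\max_{[y_-,R_0]}|\xi(\cdot,s)|>0 .
\]
Then $e^{k\tau}E$ is nondecreasing and unbounded. By Lemma~\ref{lem:scale}, $E\to0$. By Lemma~\ref{lem:out},
\begin{equation}\label{eq:Eout}
|\xi|\le CEy^M\qquad\text{for }y\ge y_- .
\end{equation}

\step{1} We show that $\int|f|\,d\omega\le CE$. Let $\psi=e^{-Ky^2}$, with $K$ so large that $\Li\psi\le-(k+1)\psi$ near $y=0$. We take $y_-<1$ inside this neighborhood. Put $I=\int|f|\psi\,d\omega$. By Kato's inequality, \eqref{eq:weak} holds for $|f|$ as an inequality, with $\xi|\xi|$ in place of $\xi^2$. Together with \eqref{eq:Eout} this gives
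\[
\dot I\le-(k+1)I+C_KS_{y_-}+CE,\qquad\int|f|\,d\omega\le C_KI+CE,
\]
where $C_K$ does not depend on $y_-$. Integrating over $[\tau-1,\tau]$ and using Lemma~\ref{lem:sink},
\[
\frac IE(\tau)\le e^{-1}\frac IE(\tau-1)+C_K^2e^{2k}\varepsilon(y_-)\frac IE(\tau-2)+C .
\]
Fix $y_-$ so that the second coefficient is at most $1/2$. Then $I/E$ is bounded.

\step{2} Reduction to finitely many modes. Split $\Si[\phi_j]$ at $y=\delta$ and $y=1$. After integration over a bounded time interval ending at $\tau$, the first part is at most $C\varepsilon(\delta)E(\tau)$ by Lemma~\ref{lem:sink}. The second is $o(E)$ by Lemma~\ref{lem:scale} and Step 1. The third is $O(E^2)$ by \eqref{eq:Eout}. Since $\delta$ is arbitrary, \eqref{eq:modes} gives, uniformly for bounded $s\ge0$,
\begin{equation}\label{eq:disc}
A_j(\tau)=e^{(\gamma/2-j)s}A_j(\tau-s)+o(E(\tau)).
\end{equation}
Let $J$ be the integer part of $k+\gamma/2$. For $j>J$ we use $|A_j(\tau-s)|\le C_je^{ks}E(\tau)$ with $s$ large, and obtain $A_j=o(E)$.

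Consider the measures $E^{-1}\bigl(f-\sum_{j\le J}A_j\phi_j\bigr)d\omega$ on $[0,\infty)$. They are bounded, have uniform Gaussian tails, and all their moments in $y^2$ tend to $0$. So they tend weakly to $0$. By Step 1 and interior estimates for \eqref{eq:xi}, the family $f/E$ is precompact in $C^1_{\loc}(0,\infty)$. Hence
\begin{equation}\label{eq:fin}
f=\sum_{j\le J}A_j\phi_j+o(E)\qquad\text{in }C^1_{\loc}(0,\infty).
\end{equation}

\step{3} We show that $\theta=|\mathbf A|/E$ is bounded below for large $\tau$, where $\mathbf A=(A_0,\dots,A_J)$. Let $k'=\max\{J-\gamma/2,0\}<k$. For $0\le s\le1$, \eqref{eq:disc} gives
\[
|\mathbf A(\tau)|\ge e^{-k's}|\mathbf A(\tau-s)|-o(E(\tau)).
\]
If the maximum defining $E(\tau)$ is attained in $[\tau-s,\tau]$, then this inequality and \eqref{eq:fin} give $\theta(\tau)\ge c$, for a fixed $c>0$. Otherwise $E(\tau)=e^{-ks}E(\tau-s)$. In either case
\[
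\theta(\tau)\ge\min\bigl\{c,\ e^{(k-k')s}\theta(\tau-s)-o(1)\bigr\}.
\]
The first case occurs at arbitrarily large times, because $e^{k\tau}E$ is unbounded. Starting from such a time and iterating with $s=1$, we keep $\theta\ge c$. At the intermediate times $\theta\ge c/2$.

\step{4} One mode dominates. This is an argument of Merle--Zaag type \cite{MZ}. The errors in \eqref{eq:disc} are now $o(|\mathbf A(\tau-s)|)$. Let $l$ be the least index with $\limsup|A_l|/|\mathbf A|>0$, and let $Y=|(A_{l+1},\dots,A_J)|$. At some arbitrarily large times $Y/|A_l|\le C$. Whenever this holds, \eqref{eq:disc} gives, for $0\le s\le1$,
\[
\frac Y{|A_l|}(\tau+s)\le e^{-s}\frac Y{|A_l|}(\tau)+o(1).
\]
Hence $Y/|A_l|\to0$, and $A_j=o(A_l)$ for all $j\ne l$. The claims follow from \eqref{eq:Eout}, \eqref{eq:disc} and \eqref{eq:fin}. Finally, $A_l\to0$ forces $l\ge\gamma/2>1$.
\end{proof}

\subsection{Matching with the stationary state}

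\begin{lemma}[No zeros near the origin]\label{lem:pos}
For large $\tau$ we have $A>0$, and $y_1(\tau)$ is bounded below.
\end{lemma}

\begin{proof}
It suffices to exclude $y_1\to0$. Indeed, otherwise $y_1>y_0$ at arbitrarily large times, for some $y_0$ less than the first zero of $\phi_l$. By \eqref{eq:mode}, $A>0$ and $\xi(y_0,\tau)>0$ for all large $\tau$. As $y_1$ is continuous, it then stays above $y_0$.

Suppose $y_1\to0$. Lemma~\ref{lem:in}, with $\kappa=1/y_0$ and $y_0$ arbitrarily small, shows that $\nu$ decays faster than any exponential. On the other hand $|A|\ge e^{-l\tau}$ for $\tau\ge\tau_1$, with $\tau_1$ large. Consider
\[
W=\frac{|f|}{y|A|}=\frac{y^{\gamma-1}|\xi|}{|A|},\qquad0\le y\le1,\quad\tau\ge\tau_1 .
\]
It is continuous, and it is unbounded because $\phi_l(0)=1$. Let $(y_i,\tau_i)$ maximize $W$ over $[0,1]\times[\tau_1,i]$. Then $\tau_i\to\infty$, and $y_i\to0$ by \eqref{eq:mode}. As $\xi$ is bounded, $y_i^{\gamma-1}\ge ce^{-l\tau_i}$, so $y_i/\nu(\tau_i)\to\infty$. Let $(r_i,t_i)$ be the corresponding points in the original variables. Lemma~\ref{lem:scale} gives $\xi(r_i,t_i)\to0$.

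By maximality and \eqref{eq:mode}, the functions
\[
F_i(r,t)=r^\gamma\,\xi(r_ir,t_i+r_i^2t)/|\xi(r_i,t_i)|
\]
satisfy $|F_i|\le(1+o(1))r$ on compact subsets of $\{r>0,\ t\le0\}$. A subsequence converges to a solution of $F_t=F_{rr}+\frac{n-1}rF_r$ with $|F|\le r$ and $|F(1,0)|=1$. For each $j$ the quantity
\[
(1-t)^{-j}\int F(y\sqrt{1-t},t)\,\phi_j(y)\,d\omega
\]
is independent of $t\le0$, and it is $O((1-t)^{1/2-j})$. So it vanishes for $j\ge1$, and $F(\cdot,0)$ is constant. This is incompatible with $|F|\le r$ and $|F(1,0)|=1$.
\end{proof}

\begin{proposition}[Matching]\label{prop:match}
We have $A\sim\xi_*(1/\nu)$. For every small $y_0>0$,
\begin{equation}\label{eq:match}
\phi_l(y_0)-o(1)\le\frac h{\nu^\gamma}\le\frac{\xi}{\xi_*(y/\nu)}\le1\qquad\text{on }[0,y_0].
\end{equation}
\end{proposition}

\begin{proof}
Define $\sigma$ by $\xi_*(1/\sigma)=A$. Since $-z\xi_*'/\xi_*\to\gamma$, \eqref{eq:mode} and Lemma~\ref{lem:pos} give
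\[
h(y_0,\tau)/\sigma^\gamma\to\phi_l(y_0),\qquad\sigma(\tau-s)^\gamma/\sigma(\tau)^\gamma\to e^{(l-\gamma/2)s}.
\]
Thus for each $\eta>0$ we have $\sigma(s)^\gamma\le(1+\eta)e^{l(\tau-s)}\sigma(\tau)^\gamma$ when $s$ is large and $\tau\ge s$. Apply Lemma~\ref{lem:in} with $\vartheta=l+1$, and use that $h$ is nonincreasing. We obtain
\[
\phi_l(y_0)\le\liminf\frac{\nu^\gamma}{\sigma^\gamma}\le\limsup\frac{\nu^\gamma}{\sigma^\gamma}\le\frac{\phi_l(y_0)}{\cos(\kappa y_0)} .
\]
Letting $y_0\to0$ gives $\nu\sim\sigma$. The outer inequalities in \eqref{eq:match} follow from the monotonicity of $h$. The middle one holds because $z^\gamma\xi_*$ increases.
\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
\step{1} The profile. Part (iii) follows from \eqref{eq:mode} and Proposition~\ref{prop:match}, since $y_0$ is arbitrary. For (ii), in the region $y\le y_0$ we have $u=Q_\mu(r)$ with $(\mu/\lam)^\gamma\in[\phi_l(y_0)-o(1),1]$. In the region $y\ge y_0$, both $\lam^2u$ and $Q(r/\lam)$ are $O(\nu^2)$ by \eqref{eq:U}. This gives uniform convergence. Since $\lam$ decreases, $\lam(t)^2u$ is bounded on $[t-\lam(t)^2,t]$, and parabolic estimates give convergence of the derivatives.

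\step{2} The law for $d\ge11$. By \eqref{eq:match}, \eqref{eq:core} and Proposition~\ref{prop:mode}, $\Si[\phi_l]=O(A^{3/2})$. So $\dot A/A=\gamma/2-l+O(A^{1/2})$, and $\gamma/2-l<0$. Hence $e^{(l-\gamma/2)\tau}A$ has a positive limit. As $A/\nu^\gamma$ also has a positive limit, $\lam\sim c(T-t)^{l/\gamma}$.

\step{3} A refined equation for $d=10$. Put $s=y^2/4$. Then $\phi_j=L_j(s)$, $\int\phi_j^2d\omega=2$, and $\Li=s\partial_{ss}+(1-s)\partial_s+2$. Define
\[
\psi_l=\frac12\phi_l\log s+\sum_{j<l}\frac{\phi_j}{l-j}-\frac12\phi_l\int_0^\infty L_l(x)^2\log x\;e^{-x}dx .
\]
Using $L_l'=-\sum_{j<l}L_j$ we find
\[
\Li\psi_l=(2-l)\psi_l-\tfrac12\phi_l,\qquad\int\psi_l\phi_l\,d\omega=0 .
\]
The function $\psi_l-\phi_l\log y$ is an even polynomial; let $c_l$ be its value at $0$. For $l=2$ the integral in the definition equals $\frac32-\gamma_{\rm E}$, so
\[
c_2=\tfrac34+\tfrac12\gamma_{\rm E}-\log2 .
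\]
Define a large number $\Theta(\tau)$ by
\begin{equation}\label{eq:Theta}
A=a_Q\,\Theta\,e^{-4(\Theta-\Theta_0)},\qquad\Theta_0=b_Q/a_Q-c_l .
\end{equation}
Since $A\sim a_Q\nu^4|\log\nu|$, we have
\begin{equation}\label{eq:nuTheta}
\log\nu=\Theta_0-\Theta+o(1),\qquad A\sim a_Q\nu^4\Theta .
\end{equation}

We compute $\Si[\phi_l]$ and $\Si[\psi_l+\Theta\phi_l]$. The region $y\ge y_0$ contributes $O(\Theta A^2)=o(\nu^4)$ to both. In the region $y\le y_0$ put $y=\nu z$. Then $0<\xi\le\xi_*(z)$, and $\xi\to\xi_*(z)$ pointwise. For $\Psi=(\psi_l+\Theta\phi_l)e^{-y^2/4}$, \eqref{eq:nuTheta} gives
\[
\Psi(\nu z)\to\log z+b_Q/a_Q,\qquad(y\Psi')(\nu z)\to1,
\]
and both are bounded by $C(1+|\log z|)$. Dominated convergence and \eqref{eq:ab} yield
\begin{equation}\label{eq:cancel}
\Si[\phi_l]=(a_Q+o(1))\nu^4,\qquad\Si[\psi_l+\Theta\phi_l]=(-b_Q+b_Q+o(1))\nu^4=o(A/\Theta).
\end{equation}
The first identity and \eqref{eq:modes} show that $\dot A/A$, and hence $\dot\Theta$, is bounded.

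Let $B=\frac12\int f\psi_l\,d\omega$. We have $0<f\le\xi_*(1/\nu)\le2A$ on $(0,y_0]$. So \eqref{eq:mode}, dominated convergence and $\psi_l\perp\phi_l$ give $B=o(A)$. By \eqref{eq:weak}, the function $\tilde A=A+B/\Theta$ satisfies
\[
\dot{\tilde A}=(2-l)\tilde A-\frac A{2\Theta}-\frac{\Si[\psi_l+\Theta\phi_l]}{2\Theta}-\frac{\dot\Theta B}{\Theta^2}.
\]
Since $\tilde A=A(1+o(1/\Theta))$, \eqref{eq:cancel} gives
\begin{equation}\label{eq:law}
\frac d{d\tau}\log\tilde A=2-l-\frac1{2\Theta}+o(\Theta^{-2}).
\end{equation}

\step{4} The laws for $d=10$. Let $l\ge3$. From \eqref{eq:Theta} and \eqref{eq:law} we get first $\Theta\sim(l-2)\tau/4$, and then $\Theta=(l-2)\tau/4+O(\log\tau)$. So the right side of \eqref{eq:law} equals $2-l-\frac2{(l-2)\tau}$ plus an integrable function. Hence $A\sim ce^{(2-l)\tau}\tau^{-2/(l-2)}$. By \eqref{eq:nuTheta}, $\nu^4\sim c'e^{(2-l)\tau}\tau^{-l/(l-2)}$, which is the stated law.

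Let $l=2$. Define $\tilde\Theta$ by \eqref{eq:Theta} with $\tilde A$ in place of $A$, so that $\tilde\Theta=\Theta+o(1)$. Then \eqref{eq:law} becomes
\[
(8\tilde\Theta-2)\,\dot{\tilde\Theta}=1+o(1/\tilde\Theta).
\]
Thus $\tilde\Theta\sim\frac12\sqrt\tau$ and $4\tilde\Theta^2-2\tilde\Theta=\tau+o(\sqrt\tau)$, which gives $\tilde\Theta=\frac12\sqrt\tau+\frac14+o(1)$. By \eqref{eq:nuTheta},
\[
\log\nu=-\frac12\sqrt\tau+\frac{b_Q}{a_Q}-1-\frac{\gamma_{\rm E}}2+\log2+o(1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exist}]
(i) Take $\rho_0^\alpha=\rho^\flat$ with $\mu$ small, and $\eta=\eta(\mu)$. By Lemma~\ref{lem:data} and Proposition~\ref{prop:trap}, every perturbed family contains a solution with $\nu\to0$ and $f/A_l\to\phi_l$. This is a type II blowup of order $l$.

(ii) It suffices to fix the order, which we again call $l$, and to show that an uncountable set of data of order $l$ contains two members whose difference changes sign at least $l-1$ times.

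By Theorem~\ref{thm:class}, every solution of order $l$ satisfies
\begin{equation}\label{eq:uni}
r^\gamma\xi(r,T-\theta)=c\,\mathcal G(\theta)\bigl(\phi_l(r/\sqrt\theta)+o(1)\bigr)\qquad\text{as }\theta\to0,
\end{equation}
locally uniformly in $r/\sqrt\theta\in(0,\infty)$. Here $c>0$ depends on the solution and $\mathcal G$ does not, and $\mathcal G(\kappa\theta)/\mathcal G(\theta)\to\kappa^l$ for each $\kappa>0$. By \eqref{eq:Lag}, the derivative of $\kappa^l\phi_l(y/\sqrt\kappa)$ at $\kappa=1$ is $l\phi_{l-1}$. So there are $\kappa>1$ and points $z_1<\dots<z_l$ at which
\begin{equation}\label{eq:alt}
\kappa^l\phi_l(z/\sqrt\kappa)-\phi_l(z)
\end{equation}
alternates in sign. Fix $\eta>0$ much smaller than the absolute values of \eqref{eq:alt} at these points. To each solution attach rational numbers $c'>0$ and $\theta_0\in(0,T)$ such that, for $\theta\le\theta_0$ and $r/\sqrt\theta\in[z_1/\sqrt\kappa,z_l]$, \eqref{eq:uni} holds with $c'$ in place of $c$ and with error at most $\eta$. An uncountable set contains two solutions $u\ne\tilde u$ with the same pair $(c',\theta_0)$ and with $\tilde T-T\ge0$ as small as we wish.

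Suppose $\tilde T>T$. Define $\theta$ by $(\kappa-1)\theta=\tilde T-T$. At time $T-\theta$ and radius $z_i\sqrt\theta$, the quantity $r^\gamma(\tilde\xi-\xi)/(c'\mathcal G(\theta))$ equals \eqref{eq:alt} up to $O(\eta)$. So $u-\tilde u$ changes sign at least $l-1$ times. By Sturm's theorem the same holds at $t=0$.

Suppose $\tilde T=T$. By backward uniqueness, $u(R,T)\ne\tilde u(R,T)$ for some $R>0$. Choose $t_1<T$ such that $u\ne\tilde u$ on $\{R\}\times[t_1,T]$ and $(u-\tilde u)(\cdot,t_1)$ has only simple zeros in $[0,R]$, say $N$ of them. For small $s>0$, the function $u(r,t+s)-\tilde u(r,t)$ also has $N$ zeros in $[0,R]$ at $t_1$, and does not vanish at $r=R$ for $t_1\le t<T-s$. The solution $u(\cdot,\cdot+s)$ blows up at $T-s$. By the previous case, the difference has at least $l-1$ sign changes in $(0,R)$ at some time after $t_1$. Hence $N\ge l-1$, and again $u_0-\tilde u_0$ changes sign at least $l-1$ times.
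\end{proof}

\appendix
\section{The steady state}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:Q}]
The trapping region is that of \cite[Appendix A]{HQSW}. In the variable $x=\log z$, the pair $q=q_*$, $p=zq_*'$ solves
\[
q_x=p,\qquad p_x=-(d-4+q)p+(d-2)q(2-q).
\]
On the curve $p=\alpha q(2-q)$, $0<q<2$, the derivative of $p-\alpha q(2-q)$ along the flow equals
\[
q^2(2-q)>0\ \text{ if }\alpha=1,\qquad-\tfrac12\gamma(\gamma-1)\,q(2-q)^2<0\ \text{ if }\alpha=\gamma/2 .
\]
The expansion $Q=1-\frac d{2(d+2)}z^2+O(z^4)$ places the orbit between these two curves for small $z$. So it stays between them, which is \eqref{eq:trap}, and it tends to $(2,0)$. The monotonicity statements follow from \eqref{eq:trap}.

The point $(2,0)$ is a node with eigenvalues $-\gamma$ and $-\Gamma$. For $d\ge11$, asymptotic integration shows that $F_*=z^\gamma\xi_*$ has a finite limit and that $zF_*'\to0$. The limit is positive because $F_*$ increases. For $d=10$ the eigenvalue is double, and
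\[
F_*=a_Q\log z+b_Q+O(z^{-1}),\qquad zF_*'=a_Q+O(z^{-1}).
\]
In this case $(zF_*')'=z^3\xi_*(z\xi_*'+8\xi_*)$. Multiplying by $1$ and by $\log z$ and integrating by parts gives \eqref{eq:ab}. In particular $a_Q>0$. In both cases $zF_*'/F_*\to0$, that is, $-z\xi_*'/\xi_*\to\gamma$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Ang} S. Angenent, The zero set of a solution of a parabolic equation, \emph{J. Reine Angew. Math.} 390 (1988), 79--96.
\bibitem{BHN} P. Biler, D. Hilhorst, T. Nadzieja, Existence and nonexistence of solutions for a model of gravitational interaction of particles II, \emph{Colloq. Math.} 67 (1994), 297--308.
\bibitem{BZ} P. Biler, J. Zienkiewicz, Blowing up radial solutions in the minimal Keller--Segel model of chemotaxis, \emph{J. Evol. Equ.} 19 (2019), 71--90.
\bibitem{CS} L. D. Chabi, Ph. Souplet, Sharp macroscopic blow-up behavior for the parabolic-elliptic Keller--Segel system in dimensions $n\ge3$, arXiv:2601.14469.
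\bibitem{CP} X.-Y. Chen, P. Pol\'a\v cik, Asymptotic periodicity of positive solutions of reaction diffusion equations on a ball, \emph{J. Reine Angew. Math.} 472 (1996), 17--51.
\bibitem{CGMN2} C. Collot, T.-E. Ghoul, N. Masmoudi, V. T. Nguyen, Refined description and stability for singular solutions of the 2D Keller--Segel system, \emph{Comm. Pure Appl. Math.} 75 (2022), 1419--1516.
\bibitem{CGMNring} C. Collot, T.-E. Ghoul, N. Masmoudi, V. T. Nguyen, Collapsing-ring blowup solutions for the Keller--Segel system in three dimensions and higher, \emph{J. Funct. Anal.} 285 (2023), 110065.
\bibitem{ESS} L. Escauriaza, G. Seregin, V. \v Sver\'ak, Backward uniqueness for parabolic equations, \emph{Arch. Ration. Mech. Anal.} 169 (2003), 147--157.
\bibitem{GMS} Y. Giga, N. Mizoguchi, T. Senba, Asymptotic behavior of type I blowup solutions to a parabolic-elliptic system of drift-diffusion type, \emph{Arch. Ration. Mech. Anal.} 201 (2011), 549--573.
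\bibitem{HV94} M. A. Herrero, J. J. L. Vel\'azquez, Explosion de solutions d'\'equations paraboliques semilin\'eaires supercritiques, \emph{C. R. Acad. Sci. Paris S\'er. I} 319 (1994), 141--145.
\bibitem{HV96} M. A. Herrero, J. J. L. Vel\'azquez, Singularity patterns in a chemotaxis model, \emph{Math. Ann.} 306 (1996), 583--623.
\bibitem{HQSW} T. Y. Hou, X. Qin, P. Song, Z. Wang, On the stability of type II blowup for the Keller--Segel system in high dimensions, arXiv:2609.16467.
\bibitem{JL} W. J\"ager, S. Luckhaus, On explosions of solutions to a system of partial differential equations modelling chemotaxis, \emph{Trans. Amer. Math. Soc.} 329 (1992), 819--824.
\bibitem{KS} E. F. Keller, L. A. Segel, Initiation of slime mold aggregation viewed as an instability, \emph{J. Theoret. Biol.} 26 (1970), 399--415.
\bibitem{Mat07} H. Matano, Blow-up in nonlinear heat equations with supercritical power nonlinearity, \emph{Contemp. Math.} 446 (2007), 385--412.
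\bibitem{MM09} H. Matano, F. Merle, Classification of type I and type II behaviors for a supercritical nonlinear heat equation, \emph{J. Funct. Anal.} 256 (2009), 992--1064.
\bibitem{MM11} H. Matano, F. Merle, Threshold and generic type I behaviors for a supercritical nonlinear heat equation, \emph{J. Funct. Anal.} 261 (2011), 716--748.
\bibitem{MZ} F. Merle, H. Zaag, Optimal estimates for blowup rate and behavior for nonlinear heat equations, \emph{Comm. Pure Appl. Math.} 51 (1998), 139--196.
\bibitem{Miz11} N. Mizoguchi, Blow-up rate of type II and the braid group theory, \emph{Trans. Amer. Math. Soc.} 363 (2011), 1419--1443.
\bibitem{Miz22} N. Mizoguchi, Refined asymptotic behavior of blowup solutions to a simplified chemotaxis system, \emph{Comm. Pure Appl. Math.} 75 (2022), 1870--1886.
\bibitem{MS07} N. Mizoguchi, T. Senba, Type-II blowup of solutions to an elliptic-parabolic system, \emph{Adv. Math. Sci. Appl.} 17 (2007), 505--545.
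\bibitem{MS11} N. Mizoguchi, T. Senba, A sufficient condition for type I blowup in a parabolic-elliptic system, \emph{J. Differential Equations} 250 (2011), 182--203.
\bibitem{MizSou} N. Mizoguchi, Ph. Souplet, Complete classification of gradient blow-up and recovery of boundary condition for the viscous Hamilton--Jacobi equation, arXiv:2110.12934.
\bibitem{RS} P. Rapha\"el, R. Schweyer, On the stability of critical chemotactic aggregation, \emph{Math. Ann.} 359 (2014), 267--377.
\bibitem{Seki} Y. Seki, Type II blow-up mechanisms in a semilinear heat equation with critical Joseph--Lundgren exponent, \emph{J. Funct. Anal.} 275 (2018), 3380--3456.
\bibitem{Senba} T. Senba, A fast blowup solution to an elliptic-parabolic system related to chemotaxis, \emph{Adv. Differential Equations} 11 (2006), 981--1030.
\bibitem{XZM} Y. Xiong, S. Zhou, C. Mu, Blow-up profiles for the parabolic-elliptic Keller--Segel--Patlak system with nonlinear sensitivity in dimensions $n\ge3$, arXiv:2612.43196.
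\end{thebibliography}

\end{document}
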